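\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\Bun{\mathrm{Bun}}
\def\CT{\mathrm{CT}}
\def\Hom{\mathrm{Hom}}
\def\Pic{\mathrm{Pic}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\C{\mathbb{C}}
\def\qlb{\overline{\mathbb{Q}}_\ell}
\def\fq{\mathbb{F}_q}
\def\PP{\mathbb{P}}
\def\AA{\mathbb{A}}
\def\cP{\mathcal{P}}
\def\cW{\mathcal{W}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\def\cG{\mathcal{G}}
\def\cO{\mathcal{O}}
\def\fp{\mathfrak{p}}
\def\fr{\mathfrak{q}}
\def\g{\mathfrak{g}}
\def\fl{\mathfrak{l}}
\def\p{\mathbf{p}}
\def\q{\mathbf{q}}
\def\bs{\bar{\sigma}}
\newcommand{\pp}[1]{\medskip\noindent\textbf{#1}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\numberwithin{equation}{section}

\title{Purity and elliptic Kostka polynomials for reductive groups}
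\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be an elliptic curve over a finite field $\fq$ of characteristic $p$. In \cite{S}, Schiffmann classified the simple summands of the Eisenstein sheaves on the stacks of coherent sheaves on $X$, and proved that they are pointwise pure. Their traces form a canonical basis of the elliptic Hall algebra. The coordinates of this basis in a PBW basis are the elliptic Kostka polynomials, which lie in $\N[\nu,t^{\pm1}]$. The proofs rest on Atiyah's classification and on the structure of the Hall algebra, both of which are special to $GL_n$.

Here we prove purity and positivity for all reductive groups. The positivity takes a sharper form, which is new even for $GL_n$. We also show that genus one is the limit of the purity theorem.

Let $G$ be split connected reductive, and let $\cP_G$ be the set of simple summands of the compactified Eisenstein sheaves on $\Bun_G$ induced from constant sheaves on $\Bun_T$. A pure complex is \emph{Hecke-lisse} if its Hecke transforms are lisse along the curve (see 3.1). Pure Hecke eigensheaves are examples.

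\begin{main}\label{A}
\emph{i)} Let $X$ be elliptic and $p$ good for $G$. Every element of $\cP_G$, and every pure Hecke-lisse complex on $\Bun_G$, is pointwise pure. In particular, so is the intersection complex of the closure of every Harder--Narasimhan stratum.

\emph{ii)} If $X$ is any curve of genus at least two and $G$ is not a torus, some element of $\cP_G$ is not pointwise pure.
\end{main}

All primes are good for $GL_n$, and all $p\geq 7$ are good for every $G$. Let $\cP^{ss}_G$ be the set of nonzero restrictions of elements of $\cP_G$ to the semistable locus. Put $\chi_n(t)=t^n+t^{n-2}+\cdots+t^{-n}$.

\begin{main}\label{B}
Let $X$ be elliptic and $p$ arbitrary.

\emph{i)} The set $\cP_G$ is in bijection with the set of pairs $\p=(h,\AA)$, where $h=(P,d)$ is a Harder--Narasimhan type and $\AA\in\cP_L^{ss}$ lives in degree $d$ on the Levi $L$ of $P$.

\emph{ii)} The sheaves have canonical Weil structures. Let $\mathbf b_\p$ be the class of the simple sheaf attached to $\p$, and $\beta_\p$ that of the extension by zero of its restriction to the stratum $h$. Then
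$$\mathbf b_\p=\beta_\p+\sum_{\q\neq\p}\tilde\daleth_{\p,\q}(\nu,t)\,\beta_\q,\qquad \tilde\daleth_{\p,\q}\in\bigoplus_{n\geq0}\nu\,\N[\nu]\,\chi_n(t).$$
Here $\nu=-q^{-1/2}$, and $q^{1/2}t^{\pm1}$ are the eigenvalues of Frobenius on $H^1(X)$. The multiplicities in Eisenstein sheaves and in constant terms lie in $\bigoplus_n\N[\nu^{\pm1}]\chi_n(t)$.

\emph{iii)} The indexing set and all these polynomials are independent of $X$, $q$ and $p$.
\end{main}

Thus the coefficient of $\nu^i$ in an elliptic Kostka polynomial is a character of $SL_2$. It is therefore symmetric, and unimodal in each parity.

For $GL_n$ the set $\cP^{ss}_G$ consists of Springer sheaves. Ben-Zvi and Nadler \cite{BN} constructed such sheaves for all $G$. Fr\u{a}\c{t}il\u{a}, Gunningham and Li \cite[\S1.2]{FGL} expected that they exhaust $\cP^{ss}_G$ for simply connected $G$, so that $\cP^{ss}_G\simeq\mathrm{Irr}\,W$. This is not so.

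\begin{main}\label{C}
For $G$ of type $G_2$ we have $|\cP_G^{ss}|\geq 7$, while $|\mathrm{Irr}\,W|=6$.
\end{main}

Later work on \cite{S} has gone in other directions. Hennecart \cite{He} described the elliptic sheaves for $GL_n$ microlocally. Yuan \cite{Yu} extended the trace isomorphism for $GL_n$ to all genera. We use Braden's theorem in the manner of Drinfeld and Gaitsgory \cite{DG}, and the Jordan decomposition of semistable bundles in the spirit of \cite{FGL}. The comparison of characteristics by nearby cycles is an idea of Gaitsgory and Raskin \cite{GR}; see also \cite{FK} for variation of the curve over $\C$. We need only a direct special case. The count in Theorem~\ref{C} is modelled on the wheel and slope conditions for shuffle algebras \cite{Ne}.

Three questions remain. In bad characteristic we only reduce pointwise purity to the fibres defined in 1.3. We do not list $\cP^{ss}_G$ for general $G$. Nor do we show for general $G$ that Eisenstein classes span a dense submodule, which is what makes the involution of \cite{S} purely algebraic.

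\pp{Plan of the paper.} Section 1 collects facts on principal bundles. Section 2 introduces $\cP_G$ and proves Theorem~\ref{B} i). Section 3 proves purity. Section 4 constructs the polynomials. Sections 5 and 6 treat $G_2$ and higher genus.

\pp{Notations.} Put $k=\overline{\mathbb F}_q$. We fix $\ell\ne p$, an isomorphism $\qlb\simeq\C$, and $q^{1/2}$. We fix $T\subset B\subset G$, order $X_*(T)$ by the positive coroots, and let $\rho$ be half the sum of the positive roots. Parabolic subgroups $P$ are standard, with Levi $L$. An elliptic curve has origin $x_0$ and Frobenius eigenvalues $\sigma,\bs$, and $\tau=\sigma q^{-1/2}$.

Complexes are constructible, and bounded on quasi-compact open sets. We write $\langle n\rangle=[n](n/2)$. \emph{Pure} means pure of weight zero over some finite field. A pure complex is geometrically semisimple \cite{BBD,SSun}. (Decompositions on quasi-compact open sets can be glued, since the Hom spaces there are finite-dimensional.) Its \emph{summands} are the simple perverse sheaves which occur, with Weil structures of weight zero. The filtration with these subquotients splits over $k$. Hence, for pure $K$ and any morphism $f$, the complex $f^*K$ is pure if and only if $f^*\PP$ is pure for all summands $\PP$ of $K$. We use this constantly.

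\section{Reminder on principal bundles over an elliptic curve}

\pp{1.1.} In this paragraph $X$ has any genus. Consider
$$\Bun_G\xleftarrow{\ \fp\ }\Bun_P\xrightarrow{\ \fr\ }\Bun_L,\qquad \CT_P=\fr_!\fp^*.$$
The functors $\CT_P$ are transitive. Components of $\Bun_L$ are indexed by $d\in\pi_1(L)$.

\begin{lem}\label{L:Braden}
The functor $\CT_P$ preserves purity. For a family of curves with a section, it commutes with $*$-direct image along a change of base.
\end{lem}

\begin{proof}
We follow \cite{DG}. Over a quasi-compact open subset of $\Bun_G$, the bundles trivialized on $nx$, for a point $x$ and $n\gg0$, form an algebraic space. A cocharacter defining $P$ acts on it by changing the trivialization. The fixed locus and the attractor classify $L$- and $P$-bundles trivialized on $nx$. So, up to smooth pullback and some $\langle m\rangle$, $\CT_P$ is hyperbolic localization. By Braden's theorem \cite{Br,Ri}, this can be computed as $(\cdot)_!(\cdot)^*$ through the attractor or as $(\cdot)_*(\cdot)^!$ through the repeller. Both claims follow.
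\end{proof}

A Harder--Narasimhan (HN) type is a pair $h=(P,d)$ such that the slope of $d$ is positive on the roots of the unipotent radical of $P$. Put $\Bun_P^{d,ss}=\fr^{-1}(\Bun_L^{d,ss})$. The following facts are in \cite{Sd}.

\smallskip
\textbf{a)} The map $\fp$ is a universal homeomorphism from $\Bun_P^{d,ss}$ onto a locally closed substack $S_h$. These strata partition $\Bun_G$. The union $U_h$ of the strata of type $\leq h$ is open and quasi-compact, and $S_h$ is closed in it.

\textbf{b)} Suppose that a bundle in $U_h$ has a $P$-reduction of degree $d+\theta$, with $\theta$ a sum of positive coroots. Then $\theta=0$ in $\pi_1(L)$, and the reduction lies in $\Bun_P^{d,ss}$.

\pp{1.2.} Now let $X$ be elliptic. Semistable bundles are strongly semistable \cite{XSun}. So if $F$ is a semistable $L$-bundle and $Z(L)^\circ$ acts on a representation $V$ by a character, then $V_F$ is semistable \cite{RR}. Semistable vector bundles of positive degree have no $H^1$. Hence, for an HN type $(P,d)$, the map $\fr:\Bun_P^{d,ss}\to\Bun_L^{d,ss}$ is a gerbe with connected unipotent band. Thus $\fr^*$ is an equivalence there, and
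\begin{equation}\label{E:HN}
\fp^*K\simeq\fr^*\CT_P(K)\langle2\dim\fr\rangle\qquad\text{on }\Bun_P^{d,ss}.
\end{equation}

Let $\Bun_L^\circ$ be the union of the components of $\Bun_L^{ss}$ whose slope is central in $G$, and let $\Bun_P^\circ$ be its preimage. Then $\fp:\Bun_P^\circ\to\Bun_G^{ss}$ is proper, and $\fr$ is smooth of relative dimension zero \cite{BN,Fr}. Let $\Bun_L^{reg}\subset\Bun_L^\circ$ be the open set where $H^*(X,(\g/\fl)_F)=0$. Over it, $\fr$ is an isomorphism and $\fp$ is \'etale.

\pp{1.3.} Let $k'\supset k$ be algebraically closed and $\Gamma\subset\Pic^0(X)(k')$ finitely generated. Let $D_\Gamma$ be the diagonalizable group with character group $\Gamma$. Let $\Pi$ be the Cartier dual of the formal group of $\Pic^0(X)$; it is pro-unipotent. After choosing a coordinate on the formal group, a representation of $\Pi$ is a vector space with a nilpotent operator.

The Fourier--Mukai transform \cite{Mu} identifies the tensor category of semistable vector bundles of degree zero with Jordan--H\"older factors in $\Gamma$ with $\mathrm{Rep}(D_\Gamma\times\Pi)$. For finite $\Gamma$ this holds in families. So, for semisimple $G$, semistable $G$-bundles are conjugacy classes of homomorphisms $D_\Gamma\times\Pi\to G$, for varying $\Gamma$ (compare \cite{FGL}).

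Write $[V]$ for the cycle of Jordan--H\"older factors of such a vector bundle. Write $\det_G$ for the map $\Bun_G\to\Pic(X)\otimes X_*(G^{ab})$. By a \emph{fibre} of $\Bun_G^{ss}$ we mean a fibre of the morphism
$$c_G:F\mapsto([\g_F],\det\nolimits_GF).$$

\begin{lem}\label{L:fin}
On a set of $k$-points of $\Bun_L^\circ$ where $[\fl_F]$ is constant, $c_G$ takes finitely many values if and only if $\det_L$ does.
\end{lem}

\begin{proof}
The characters of $G$ and the determinants of the $Z(L)^\circ$-weight spaces of $\g$ generate a subgroup of finite index in $X^*(L)$. This gives one direction. Conversely, $L/Z(G)\to L_{ad}\times(L/Z(G))^{ab}$ has finite kernel, say of order $m$. If $\det_L$ takes finitely many values, the $m$-th powers of the factors of $\g_F$ therefore lie in a fixed finitely generated subgroup of $\Pic^0(X)(k)$. Such a subgroup is finite.
\end{proof}

\section{Eisenstein sheaves and constant terms}

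\pp{2.1.} In this paragraph $X$ has any genus $g$. For $\lambda\in X_*(T)$, let $\mathcal K^\lambda$ be Kontsevich's compactification of $\Bun_B^\lambda$. It classifies a $G$-bundle $F$ and a stable map of genus $g$ and class $\lambda$ to $F/B$, of degree one over $X$. The map $\pi:\mathcal K^\lambda\to\Bun_G$ is proper with finite relative stabilizers \cite{AO}. The stack $\mathcal K^\lambda$ is smooth, being open in the stack of $B$-bundles on prestable degenerations of $X$. Both facts hold over any base; see \cite{Ca,Da}. The complex $R_\lambda=\pi_!\qlb$ is pure, and self-dual up to shift and twist. We define $\cP_G$ to be the set of summands of the $R_\lambda$.

Let $M_\theta$ be the stack of stable maps of class $\theta$ from one-pointed rational curves to $G/B$ which send the marked point to the base point. It is smooth and proper over $\Z$. A point of $\mathcal K^\lambda$ consists of a $B$-bundle of degree $\lambda+\theta$, distinct points $x_1,\dots,x_m$, and trees of classes $\theta_1,\dots,\theta_m$ attached at these points, with $\sum\theta_i=\theta$.

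Fixing the $\theta_i$ defines a stratum. Up to nilpotents and permutations, it is a bundle over $(X^m\setminus\Delta)\times\Bun_B^{\lambda+\theta}$ with fibre $\prod M_{\theta_i}$ and connected structure group $B^m$. So the $!$-direct image of $\qlb$ from the stratum to $\Bun_B^{\lambda+\theta}$ has constant cohomology sheaves. Their fibres are the permutation invariants in
\begin{equation}\label{E:bubble}
H_c^*(X^m\setminus\Delta)\otimes H^*(M_{\theta_1})\otimes\cdots\otimes H^*(M_{\theta_m}).
\end{equation}
Let $e_\lambda$ be the class of $\fp_!\qlb$, for $\fp:\Bun_B^\lambda\to\Bun_G$, in the Grothendieck group of Weil sheaves. Such classes are determined by their traces over all $\mathbb F_{q^e}$. We obtain
\begin{equation}\label{E:R}
[R_\lambda]=\sum_{\theta\geq0}m_\theta\,e_{\lambda+\theta},\qquad m_0=1,
\end{equation}
where the $m_\theta$ are virtual Frobenius modules. The sum is locally finite, that is, finite on each quasi-compact open set.

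Define $H_c^*(\Bun_G,-)$ as the colimit over quasi-compact open sets. Exhausting $\mathcal K^\lambda$ by open unions of strata, we also obtain:

\smallskip
$(*)$ \emph{For any $K$, the space $H_c^*(\Bun_G,R_\lambda\otimes K)$ is a filtered colimit of cohomologies of iterated extensions of shifts of the complexes $R\Gamma_c(\Bun_T^\mu,\CT_BK)$.}

\begin{lem}\label{L:member}
If the class of a pure complex is a locally finite combination of the $e_\lambda$, with virtual Frobenius modules as coefficients, then its summands lie in $\cP_G$.
\end{lem}

\begin{proof}
By inverting (\ref{E:R}), the class is locally a finite combination of the $[R_\mu]$. Perverse cohomology sheaves of different degrees have different weights, so no constituent cancels in the class.
\end{proof}

The same proof applies to any family of pure complexes satisfying a relation like (\ref{E:R}). So Drinfeld's compactification \cite{BG}, and Laumon's for $GL_n$, define the same set $\cP_G$.

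\pp{2.2.} Let $X$ be elliptic. For $\phi=\sum\phi_\lambda z^\lambda$ put $E^G(\phi)=\sum\phi_\lambda q^{\langle\rho,\lambda\rangle}e_\lambda$. Set
$$(q_1,q_2,q_3)=(\sigma,\bs,q^{-1}),\qquad c(x)=\frac{\zeta_X(x)}{\zeta_X(x/q)}=\prod_{i=1}^3\frac{1-q_ix}{1-x/q_i},$$
and expand $c$ in powers of $x$. The constant term formula of Langlands and Gindikin--Karpelevich \cite[II.1.7]{MW} states that, on $\Bun_L^d$,
\begin{equation}\label{E:GK}
q^{\langle\rho-\rho_L,d\rangle}\,\CT_P\,E^G(\phi)=\sum_wE^L\Big(w(\phi)\prod_{\alpha>0,\ w^{-1}\alpha<0}c(z^{-\alpha})\Big).
\end{equation}
Here $\alpha$ runs over coroots, and $w$ over the elements of $W$ such that $w^{-1}$ keeps the positive roots of $L$ positive. For fixed $d$, only finitely many terms contribute.

\begin{prop}\label{P:CT}
Let $\PP\in\cP_G$. The summands of $\CT_P(\PP)$ lie in $\cP_L$, and $\CT_B(\PP)\neq0$.
\end{prop}

\begin{proof}
The first claim follows from Lemmas \ref{L:Braden} and \ref{L:member}, applied to $\CT_P(R_\lambda)$, and from (\ref{E:R}) and (\ref{E:GK}). If $\CT_B(\PP)=0$, then $(*)$ gives $\Hom^*(R_\lambda,D\PP)=0$ for all $\lambda$. This is impossible, as $D\PP\in\cP_G$.
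\end{proof}

\pp{2.3.} Let $\p=(h,\AA)$ be as in Theorem~\ref{B}. Let $\Delta_\p$ be the extension by zero of the simple perverse sheaf $\fr^*\AA\langle\dim\fr\rangle$ on $S_h$, and let $\PP_\p$ be its intermediate extension.

\begin{prop}\label{P:class}
The map $\p\mapsto\PP_\p$ is a bijection onto $\cP_G$. The intersection complex of every $\overline{S_h}$ lies in $\cP_G$.
\end{prop}

\begin{proof}
Let $\PP\in\cP_G$, and let $S_h$ contain the generic point of its support. Then $\PP|_{U_h}$ is simple and supported on $S_h$. By (\ref{E:HN}) and Proposition~\ref{P:CT}, $\PP=\PP_\p$ for a unique $\p$.

Conversely, let $\AA$ occur in the complex $R^L_\lambda$ for $L$. Consider a point of $\mathcal K^\lambda$ over $F\in U_h$, and project it to $F/P$. By 1.1 b), the main component gives the canonical reduction and the trees are contracted. So $R_\lambda|_{U_h}$ is the direct image of $\fr^*R_\lambda^L$ from $S_h$, and $\PP_\p$ occurs in it.

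Finally, for $\lambda$ sufficiently antidominant, $\Bun_{B\cap L}^\lambda\to\Bun_L$ is smooth at the split bundles. So the image of $\pi$ is a whole component, and the constant sheaf is a summand of $R^L_\lambda$. Thus the constant sheaf on each $\Bun_L^{d,ss}$ lies in $\cP_L^{ss}$.
\end{proof}

\section{Purity}

\pp{3.1.} Let $H_V$, for $V$ a representation of the dual group, be the Hecke functor from $\Bun_G$ to $X\times\Bun_G$ \cite{BG}, normalized so as to preserve purity. A pure complex $K$ is \emph{Hecke-lisse} if every summand of every $H_V(K)$ has the form $\mathcal L[1]\boxtimes K'$, with $\mathcal L$ a local system on $X$.

A cocharacter $\chi$ of $Z(L)$ defines an action $a_\chi:X\times\Bun_L\to\Bun_L$, in which $x$ twists by $\chi(\cO(x-x_0))$. A simple perverse sheaf $\AA$ on $\Bun_L$ is \emph{monodromic} if $a_\chi^*\AA\simeq\mathcal L_\chi\boxtimes\AA$, with $\mathcal L_\chi$ a local system, for all $\chi$ in some basis of $X_*(Z(L))\otimes\mathbb Q$. A pure complex $K$ is \emph{admissible} if all summands of all $\CT_P(K)$ are monodromic, including for $P=G$. By transitivity, the summands of $\CT_P(K)$ are then admissible for $L$.

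\begin{lem}\label{L:adm}
Elements of $\cP_G$ and pure Hecke-lisse complexes are admissible.
\end{lem}

\begin{proof}
Central twisting does not change the flag bundle, so $a_\chi^*R^L_\lambda=\qlb\boxtimes R^L_\lambda$. Hence elements of $\cP_L$ are monodromic, and Proposition~\ref{P:CT} gives the first case.

Let $K$ be Hecke-lisse. Let $\chi$ be a cocharacter of $Z(L)$ which is dominant for $G$, and let $V$ have highest weight $\chi$. Stratify the Hecke correspondence of $P$-bundles by the change of degree in $\pi_1(L)$. The Satake equivalence is compatible with restriction to Levi subgroups \cite[\S4.3]{BG}. Hence $(\mathrm{id}\times\CT_P)H_V(K)$ is an iterated extension of pure complexes $H^L_{V'}\CT_P(K)\langle m\rangle$, where $V'$ runs over the isotypic parts of $V$ for the centre of the dual Levi.

For weight reasons, every summand of one of these pieces is a summand of the whole. One $V'$ is the character $\chi$. The corresponding functor is pullback along the twist by $\chi(\cO(\pm x))$, the sign depending on conventions. So for a summand $\AA$ of $\CT_P(K)$ we have $a_{\pm\chi}^*\AA\simeq\mathcal L\boxtimes\AA'$. Restriction to $x_0$ shows that $\AA'=\AA$. Such $\chi$ span $X_*(Z(L))\otimes\mathbb Q$.
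\end{proof}

\begin{theo}\label{T:pure}
If $p$ is good for $G$, admissible complexes are pointwise pure.
\end{theo}

With Lemma~\ref{L:adm} and Proposition~\ref{P:class}, this gives Theorem~\ref{A} i). We first show that purity survives restriction to fibres, and then identify the fibres with nilpotent cones.

Let $\cW$ be the class of compositions of smooth morphisms and finite representable universal homeomorphisms. It is stable under base change, and pullback along its members preserves purity. It contains torsors under finite group schemes over $k$. If $Z$ is finite and diagonalizable, then $\Bun_Z$ is the product of $BZ$ and a finite group scheme. So $\Bun_Z$-torsors, and their sections, belong to $\cW$.

\pp{3.2.} The next statement holds for every $p$.

\begin{prop}\label{P:fibre}
The restriction of an admissible complex to a fibre of $\Bun_G^{ss}$ is pure.
\end{prop}

\begin{proof}
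We may assume that the complex is a simple perverse sheaf $K$, and we work on $\Bun_G^{ss}$.

\emph{Step 1. The choice of a Levi subgroup.} Let $F$ be a geometric generic point of the support of $K$. Its adjoint bundle corresponds to a homomorphism $D_\Gamma\times\Pi\to G_{ad}$. Let $L\subset G$ be the centralizer of the image of the maximal torus of $D_\Gamma$. We may assume that $L$ is standard; it may equal $G$.

As $D_\Gamma\times\Pi$ is commutative, $F$ reduces to an $L$-bundle $F_L$. The Jordan--H\"older factors of $\fl_{F_L}$ are torsion, and those of $(\g/\fl)_{F_L}$ are not. So $F_L$ lies in $\Bun_L^{reg}$. Torsion points are defined over $k$, so $[\fl_{F_L}]$ is constant on the closure of $F_L$.

On $\Bun_L^{reg}$, the pure complex $\CT_P(K)$ is the \'etale pullback $\fp^*K$. It therefore has an unshifted simple direct summand $\AA$ on $\Bun_L^\circ$ whose support has generic point $F_L$.

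\emph{Step 2. $K$ is a summand of $\fp_*\fr^!\AA$.} By adjunction, the projection $\fr_!\fp^*K\to\AA$ gives $\psi:K\to\fp_*\fr^!\AA$. Over $\Bun_L^{reg}$, the composition
$$\fp^*K\xrightarrow{\ \fp^*\psi\ }\fp^*\fp_*\fr^!\AA\longrightarrow\fr^!\AA$$
is that projection, which is a nonzero map of perverse sheaves. As $\fp$ is \'etale there, ${}^pH^0(\psi)\neq0$. The complex $\fp_*\fr^!\AA$ is pure, so the claim follows.

\emph{Step 3. Restriction to a fibre.} Let $Y$ be the closed substack, of the component of $\Bun_L^\circ$ containing $F_L$, on which $[\fl_F]=[\fl_{F_L}]$. It contains the support of $\AA$. Since $\AA$ is monodromic, there is an action $a$ of $J=X^n$ on $Y$ with $a^*\AA\simeq\mathcal L\boxtimes\AA$, such that $\det_L$ is equivariant through an isogeny.

Let $Y_\delta$ be a fibre of $\det_L$ in $Y$. Then $a:J\times Y_\delta\to Y$ is a torsor under the kernel of this isogeny. So $\mathcal L\boxtimes\AA|_{Y_\delta}$ is pure. Its $*$- and $!$-restrictions to $0\times Y_\delta$ agree up to $\langle2n\rangle$. Hence $\AA|_{Y_\delta}$ is pure.

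Let $\mathcal X$ be a fibre of $\Bun_G^{ss}$. The map $c_G\circ\fp$ factors through $\fr$. So $\fp^{-1}(\mathcal X)=\fr^{-1}(\mathcal X_L)$, where $\mathcal X_L$ is the preimage of $\mathcal X$ in $\Bun_L^\circ$. By Lemma~\ref{L:fin}, $Y\cap\mathcal X_L$ is open and closed in a finite union of the $Y_\delta$. Thus $\AA|_{\mathcal X_L}$ is pure. As $\fr$ is smooth and $\fp$ is proper, base change shows that $(\fp_*\fr^!\AA)|_{\mathcal X}$ is pure. By Step 2, so is $K|_{\mathcal X}$.
\end{proof}

\pp{3.3.} Let $\cN_H$ denote the nilpotent cone of a reductive group $H$. The next lemma covers supersingular curves; for ordinary ones compare \cite{FGL}. The trace projection is the device of Bardsley and Richardson \cite{BR}.

\begin{lem}\label{L:Springer}
Let $G$ be simple, adjoint and not of type $A$, with $p$ good. The reduced scheme $\cU$ of homomorphisms $\Pi\to G$ is $G$-equivariantly isomorphic to $\cN_G$.
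\end{lem}

\begin{proof}
There is a representation $V$ whose trace form on $\g$ is nondegenerate. In exceptional types take $V=\g$. In classical types, the exterior and symmetric squares of the standard representation of dimension $N$ have trace forms $N-2$ and $N+2$ times the standard one. As $p$ is odd, one of them works. We get an equivariant projection $pr:\mathfrak{gl}(V)\to\g$. By 1.3, $\cU$ is a closed subvariety of the nilpotent cone of $\mathfrak{gl}(V)$.

Let $U$ be the unipotent radical of $B$. The scheme $\cU_+=\Hom(\Pi,U)$ classifies $U$-bundles trivialized at $x_0$, so it is a smooth closed subvariety of $\cU$. Its tangent space at the origin is $\mathfrak u\otimes H^1(X,\cO)\simeq\mathfrak u\subset\mathfrak{gl}(V)$. A regular dominant cocharacter contracts $\cU_+$ to the origin. Hence $pr$ maps $\cU_+$ to $\mathfrak u$, and by the graded Nakayama lemma this map is an isomorphism.

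We obtain $f:G\times^B\mathfrak u\simeq G\times^B\cU_+\to\cU$, and $pr\circ f$ is the Springer resolution. The map $f$ is surjective. Indeed, the kernel of $G_{sc}\to G$ has order prime to $p$, so any $u\in\cU$ lifts uniquely to $G_{sc}$. The stack $\Bun_{G_{sc}}^{ss}$ is irreducible, so by 1.2 all its points have a Borel reduction of degree zero. Thus $u$ is conjugate into $U$.

The Springer resolution has the same global functions as $\cN_G$ \cite[\S8]{Ja}. Since $\cU$ is affine, $f$ factors through a surjection $\cN_G\to\cU$. This is a section of $pr$, hence an isomorphism.
\end{proof}

\begin{prop}\label{P:chart}
Let $p$ be good for $G$, and let $F$ be a $k$-point of a fibre $\mathcal X$. There are a connected reductive group $H$, for which $p$ is good, and a morphism $f:[\cN_H/H]\to\mathcal X$ in $\cW$ whose image contains $F$.
\end{prop}

\begin{proof}
We first treat simple adjoint groups, with one more requirement. The family $f$ must arise by twisting a fixed bundle $F_0$ by a family of torsors under the corresponding inner form of $G_{sc}$.

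Suppose that $G$ is not of type $A$. For a suitable finite $\Gamma$, and up to nilpotents, $\mathcal X$ is open and closed in $[\Hom(D_\Gamma\times\Pi,G)/G]$. Homomorphisms from a diagonalizable group are rigid. So this stack is a disjoint union of stacks $[\cU^s/G^s]$, where $s:D_\Gamma\to G$ and the superscript denotes scheme-theoretic fixed points. The group $G^s$ is smooth with reductive identity component \cite[A.8]{CGP}.

Take the $s$ attached to $F$, let $F_0$ be the bundle defined by $s$, and put $H=(G_{sc}^s)^\circ$. By Lemma~\ref{L:Springer}, the reduced scheme of $\cU^s$ is $\cN_H$. The map $[\cN_H/H]\to[\cN_H/G^s]$ is smooth, and gives $f$. The unique lifts $\Pi\to G_{sc}$ commute with $s$, and provide the required torsors. If $G$ is classical, so is $H$. Otherwise $p\geq5$, and $p\geq7$ if the rank is $8$. So $p$ is good for $H$.

Suppose that $G=PGL_n$, and lift $F$ to a semistable vector bundle $V$. The Fourier--Mukai equivalences identify semistable bundles of a given slope with torsion sheaves. So the bundles with the same stable factors as $V$ form a stack $[\prod\cN_{GL_{m_i}}/\prod GL_{m_i}]$, up to nilpotents. This stack is open and closed in a fibre for $GL_n$, because $[\mathrm{End}\,V]$ and $\det V$ determine the stable factors up to finitely many choices. That fibre is a $\Bun_{\mu_n}$-torsor over an open and closed part of $\mathcal X\times B\mathbb G_m$. Taking $H=\prod SL_{m_i}$, we get $f\in\cW$. Equivariant line bundles on $\cN_H$ are trivial. Hence the determinant of the universal vector bundle is pulled back from $X$, and the extra requirement holds.

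Taking products, we obtain such an $f_{ad}$ for the group $G_{ad}$ of a general $G$. Let $Z$ be the centre of the derived group. The map $\varphi:\Bun_G\to\Bun_{G_{ad}}\times\Bun_{G^{ab}}$ is a $\Bun_Z$-torsor over a union of components. Twisting by a torsor under the inner form of $G_{sc}$ identifies the lifts to $G$ of $F_0$ with the lifts of the twisted bundle, and does not change the $G^{ab}$-bundle. So, for a suitable lift of $F_0$, twisting defines $f:[\cN_H/H]\to\mathcal X$ with $F$ in its image and $\varphi f=(f_{ad},\text{const})$.

As a map to $\mathcal X_{ad}\times BG^{ab}$, where $\mathcal X_{ad}$ is the fibre for $G_{ad}$, the composition $\varphi f$ is in $\cW$. Now $f$ is a section of a $\Bun_Z$-torsor followed by a base change of $\varphi f$. So $f\in\cW$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:pure}]
By (\ref{E:HN}), and since $p$ is good for all Levi subgroups, it suffices to consider the stalk of an admissible complex $K$ at a semistable bundle $F$. By Propositions \ref{P:fibre} and \ref{P:chart}, $f^*K$ is a pure complex on $[\cN_H/H]$. Lusztig \cite[24.6]{Lu} proved that, in good characteristic, the intersection complexes of equivariant local systems on unipotent classes are pointwise pure. The unipotent variety is equivariantly homeomorphic to $\cN_H$. So $f^*K$ is pointwise pure.
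\end{proof}

\section{The elliptic Kostka polynomials}

\pp{4.1.} In this section $p$ is arbitrary. Let $S\subset\mathbb A^5_{\Z[1/\ell]}$ parametrize smooth Weierstrass cubics. Let $\mathbb K$ be its function field and $\cG=\mathrm{Gal}(\overline{\mathbb K}/\mathbb K)$. The action of $\cG$ on $H^1$ of the generic curve has Zariski dense image in $GL_2$.

Let $\cP_G^0$ be the set of summands of the $R_\lambda$ over $\overline{\mathbb K}$. The semisimplicity of the $R_\lambda$ and of their constant terms, and Proposition~\ref{P:CT}, hold over $\overline{\mathbb K}$ by the usual spreading out \cite[\S6]{BBD}. Note that the finitely many $\mu$ needed in Lemma~\ref{L:member}, on a given quasi-compact open set, do not depend on the curve.

Given $X/\fq$, lift its Weierstrass coefficients to algebraically independent Witt vectors. This gives $\overline{\mathbb K}\subset\overline{\mathbb Q}_p$, and a curve over $\overline{\Z}_p$. Let $j$ and $i$ be the inclusions of the generic and special fibres. The functor of nearby cycles $\Psi=i^*j_*$ is t-exact and commutes with duality. By Lemma~\ref{L:Braden} it commutes with $\CT_P$.

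\begin{prop}\label{P:spec}
The functor $\Psi$ induces a bijection $\cP_G^0\to\cP_G$.
\end{prop}

\begin{proof}
Since $\mathcal K^\lambda$ is smooth and $\pi$ is proper, the complex $R_\lambda$ over $\overline\Z_p$ is $j_*$ of its generic fibre, and restricts to $R_\lambda$ on the special fibre. So for $\PP\in\cP_G^0$, the perverse sheaf $\Psi\PP$ is a direct summand of a shift of some $R_\lambda$, and is semisimple. Every element of $\cP_G$ occurs in some $\Psi\PP$.

Let $\PP'\in\cP_G^0$ and $K=j_*D\PP'$. Then $\CT_BK=j_*\CT_BD\PP'$ is a sum of shifted constant sheaves on each $\Bun_T^\mu$. So the specialization map, from $R\Gamma_c(\Bun_T^\mu,\CT_BK)$ on the special fibre to that on the generic fibre, is an isomorphism.

The stratification behind $(*)$ exists over $\overline\Z_p$, and (\ref{E:bubble}) is constant over this base. Hence specialization is an isomorphism on $H_c^*(\Bun_G,R_\lambda\otimes K)$. It is then also one on the direct summand $H_c^*(\Bun_G,j_*\PP\otimes K)$. Dualizing in degree zero gives
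$$\dim\Hom(\Psi\PP,\Psi\PP')=\dim\Hom(\PP,\PP').$$
So the $\Psi\PP$ are simple and distinct.
\end{proof}

\pp{4.2.} Call a finite-dimensional representation of $\cG$ \emph{algebraic} if its composition factors come from algebraic representations of $GL_2$. This class is stable under subquotients, extensions, duals and tensor products. So if $V\otimes V'$ and $V'\ne0$ are algebraic, then $V$ is algebraic.

For algebraic $V$, the Zariski closure of $\cG$ in $GL_2\times GL(V)$ is an extension of $GL_2$ by a unipotent group. In particular it is connected, and its projective representations lift to linear ones.

\begin{prop}\label{P:Galois}
Every $\PP\in\cP^0_G$ is fixed by $\cG$. These sheaves have $\cG$-equivariant structures, unique up to Tate twist, such that the multiplicity spaces of $\PP$ in the ${}^pH^iR_\lambda$, and those of $\PP'\in\cP_L^0$ in the ${}^pH^i\CT_P(\PP)$, are all algebraic.
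\end{prop}

\begin{proof}
Let $\Phi_\mu(K)$ be the total cohomology of the stalk of $\CT_BK$ at $\mu(\cO(x_0))$. We first show that $\Phi_\mu(R_\lambda)$ is algebraic.

The components of the $T$-fixed locus of $M_\theta$ are finite quotients of products of the $\overline M_{0,n}$ \cite{Ko}. As $M_\theta$ is smooth and proper, the localization theorem shows that its cohomology is of Tate type. So (\ref{E:bubble}) is algebraic. By (\ref{E:R}) and (\ref{E:GK}), over a dense open subset of $S$ the alternating Frobenius traces on $\Phi_\mu(R_\lambda)$ are the values of one virtual character of $GL_2$. By Lemma~\ref{L:Braden}, different degrees have different weights and do not cancel. Chebotarev's theorem gives the claim.

Write $\bigoplus_i{}^pH^iR_\lambda=\bigoplus_\PP V_{\lambda,\PP}\otimes\PP$. The perverse filtration splits geometrically, so
$$\bigoplus_\PP V_{\lambda,\PP}\otimes\Phi_\mu(\PP)$$
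is algebraic as well. Given $\PP$, choose $\lambda$ and $\mu$ so that its term is nonzero, using Proposition~\ref{P:CT}. The group $\cG$ permutes the terms through a connected group, so it fixes $\PP$.

It then acts projectively on $\Phi_\mu(\PP)$. The representation $\mathrm{End}\,\Phi_\mu(\PP)$ embeds in the endomorphisms of the term, so it is algebraic. Hence the projective action lifts to an algebraic one, uniquely up to a power of $\det$. As $\mathrm{End}\,\PP=\qlb$, the lift defines an equivariant structure on $\PP$.

With this structure all $V_{\lambda',\PP}$ are algebraic, and then so are all $\Phi_{\mu'}(\PP)$. Finally, let $M$ be the multiplicity space of $\PP'$ in ${}^pH^i\CT_P(\PP)$. By transitivity, $M\otimes\Phi_{\mu'}(\PP')$ is a subquotient of $\Phi_{\mu'}(\PP)$. Choosing $\mu'$ with $\Phi_{\mu'}(\PP')\neq0$, we see that $M$ is algebraic.
\end{proof}

\pp{4.3.} \emph{Proof of Theorem~\ref{B}.} Part i) is Proposition~\ref{P:class}. A lift of Frobenius to the local Galois group gives $\Psi\PP$ a Weil structure, pure of some weight $w$. By Lemma~\ref{L:Braden}, the centre of $GL_2$ has weight $w+i$ on the degree $i$ part of $\Phi_\mu(\PP)$. So $w$ is an integer independent of $X$. Twisting by $(w/2)$ removes the ambiguity of Proposition~\ref{P:Galois}, and gives the canonical Weil structure.

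Consider a multiplicity space in degree $i$, for these structures. Up to semisimplification, Frobenius acts on it through a representation of $GL_2$ independent of $X$, times a power of $q^{1/2}$. By purity it has weight $i$. So its eigenvalues are the $q^{i/2}\tau^n$, where $n$ runs over the weights of a representation of $SL_2$ independent of $X$. If $\chi$ is the character of this representation, we attach the term $\nu^{-i}\chi(t)$ to the space. At $(\nu,t)=(-q^{-e/2},\tau^e)$ this term gives its contribution to the trace over $\mathbb F_{q^e}$.

By (\ref{E:HN}), the restriction of $\PP_\p$ to a stratum $S_h$ is pure, and is a sum of shifts of the $\Delta_\q$ with $\q$ of type $h$. We define $\tilde\daleth_{\p,\q}$ as the sum of the terms attached to the multiplicity spaces of $\Delta_\q$. If $\p$ is not of type $h$, these spaces lie in negative degrees, because $\PP_\p$ is an intermediate extension. If $\p$ is of type $h$, there is a single space, of dimension one and degree zero, and its term is $1$. This proves ii).

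For iii), it remains to check that the bijections of Proposition~\ref{P:spec} respect the labels $\p$. We use induction on the semisimple rank. For $P\neq G$, a sheaf has label $((P,d),\AA)$ exactly when the coefficient of $\AA$ in its constant term, normalized as above, has a nonzero term of degree zero. This condition does not depend on $X$. The remaining sheaves are those which meet the semistable locus. \qed

\pp{4.4.} For $G=GL_n$ we recover the polynomials $\tilde\daleth_{\p,\q}$ of \cite[\S6.4]{S} for paths without vertical edges. The Weil structures agree. Indeed, the two structures on a Springer sheaf differ by a scalar. So our Frobenius acts by a scalar on the multiplicity space which contains the representation of the symmetric group. On an ordinary curve this forces $SL_2$ to act trivially on that space, and the scalar is then $1$ for every curve.

By the $SL_2(\Z)$-invariance proved in \cite{S}, any pair of paths can be moved off the vertical. So Theorem~\ref{B} applies to all the $\tilde\daleth_{\p,\q}$ of \cite{S}. The $\daleth_{\p,\q}$ are combinations of these with coefficients in $\N[\nu]$, so they too have $SL_2$-characters as coefficients.

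Here is an example for general $G$. Let $\lambda\leq\mu$, and suppose that every coweight between them is dominant and regular. Let $\p,\q$ be the labels of types $(B,\lambda)$ and $(B,\mu)$. Then $\tilde\daleth_{\p,\q}$ is the coefficient of $z^{\mu-\lambda}$ in
$$\prod_{\alpha>0}(1-z^\alpha)\zeta_X(z^\alpha/q)=\prod_{\alpha>0}\frac{(1+\nu tz^\alpha)(1+\nu t^{-1}z^\alpha)}{1-\nu^2z^\alpha}.$$
Indeed, Drinfeld's Eisenstein sheaves have the self-dual classes $\pm E^G(z^{\lambda}\prod_\alpha\zeta_X(z^\alpha/q))$ \cite[\S2.2]{BG}. So $\pm E^G$ of $z^\lambda$ times the product above is self-dual. On $U_{(B,\mu)}$ it differs from $\mathbf b_\p$ by a self-dual class of negative weights, which must vanish.

\section{The group $G_2$}

We prove Theorem~\ref{C}. By Theorem~\ref{B} we may take $X$ ordinary. Then all multiplicative relations between $q_1,q_2,q_3$ follow from $q_1q_2q_3=1$. We view the $e_\lambda$ as finitely supported functions on $\Bun_G(\fq)$. Coroots of $G$ are viewed as roots on the dual torus $\check T$.

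\pp{5.1.} Put
$$\omega(x)=\frac{\prod_i(1-q_ix)}{x(1-x)},\qquad\Omega=\prod_{\alpha>0}\omega(z^\alpha),\qquad\Sigma(\phi)=\sum_{w\in W}w(\phi\,\Omega).$$
The image $I$ of $\Sigma$ on $\C[\check T]$ is an ideal of $\C[\check T]^W$. Since $c(x)=\omega(x)/\omega(x^{-1})$, formula (\ref{E:GK}) says that the generating series of $\CT_BE^G(\phi)$ is $\Omega^{-1}\Sigma(\phi)$, up to normalization. Here $\Omega^{-1}=z^{-2\check\rho}(1+\text{lower terms})$, where $2\check\rho=\sum_{\alpha>0}\alpha$. Let $I'\subset I$ consist of the elements whose weights are all $\leq2\check\rho$.

\begin{lem}\label{L:lower}
We have $|\cP_G^{ss}|\geq\dim I'$.
\end{lem}

\begin{proof}
Suppose that $\Sigma(\phi)\in I'$, and put $f=E^G(\phi)$. Then $\CT_Bf$ vanishes in all degrees $\mu\not\leq0$. Let $(P,d)$ be an HN type with $P\neq G$. No $\mu$ with image $d$ is $\leq0$. So $\CT_Pf$ is orthogonal to all the $e^L_\mu$ on $\Bun_L^d$. By (\ref{E:GK}) it is a finite combination of them, so it vanishes there. By (\ref{E:HN}), $f$ is supported on the semistable locus.

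By (\ref{E:R}), $f$ therefore lies in the span of the trace functions of $\cP_G^{ss}$. As $f$ determines $\Sigma(\phi)$, the lemma follows.
\end{proof}

\begin{lem}\label{L:wheel}
The ideal $I$ has codimension at most $7$.
\end{lem}

\begin{proof}
Let $z\in\check T$. Call a root $\beta$ \emph{special} if $z^\beta$ is one of the $q_i^{-1}$.

Suppose that the special roots lie in an open half-plane. After conjugation, they are all negative. Choose $\phi$ such that $\phi\Omega$ is regular and nonzero at $z$, and vanishes at the other points of $Wz$. Then $\Sigma(\phi)(z)\neq0$.

Otherwise there is a positive linear relation between two or three special roots. By our assumption on the $q_i$, it has the form $\beta_1+\beta_2+\beta_3=0$ with $z^{\beta_i}=q_i^{-1}$. The same assumption shows that no other root is special, and that no root takes the value $1$. In particular $z$ has trivial stabilizer. Near $z$, the ideal $I$ is thus generated by the $w\Omega$. For each $i$, some positive system contains $\beta_i$ and neither of the other two. So $I$ locally contains the coordinates $1-q_1z^{\beta_1}$ and $1-q_2z^{\beta_2}$, and $z$ contributes at most $1$.

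It remains to count such $z$ modulo $W$. Ordered triples of roots with sum zero form one orbit of short triples, one orbit of long triples, and three orbits of mixed triples. They span sublattices of index $1$, $3$ and $1$ respectively. This gives $1+3+3=7$ points.
\end{proof}

\pp{5.2.} Write dominant weights as $a\varpi_1+b\varpi_2$, with $\varpi_1$ short. Those which are $\leq2\check\rho$ are given by $2a+3b\leq10$ and $a+2b\leq6$. For $b=0,1,2,3$ there are $6,4,3,1$ of them, so $14$ in all. Hence $\dim I'\geq14-7$, and Theorem~\ref{C} follows. \qed

\section{Curves of higher genus}

For $X=\mathbb P^1$, formula (\ref{E:HN}) still holds and the semistable loci are discrete. So every pure complex is pointwise pure. Now let $X$ have genus $g\geq2$ and canonical bundle $K_X$. We prove Theorem~\ref{A} ii), extending $\fq$ as needed.

\pp{6.1.} Put $a=1$ if $g$ is even, and $a=2$ if $g$ is odd. Let $\xi$ be a line bundle of the even degree $g-1-a$. Put $V=\cO\oplus\xi$, and let $Q$ be the projective scheme of line subsheaves of $V$ of degree $-a$.

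\begin{lem}\label{L:impure}
For suitable $\xi$, the cohomology of $Q$ is not pure.
\end{lem}

\begin{proof}
The subsheaves of $\cO$ and of $\xi$ form closed subschemes $Q_1=S^aX$ and $Q_2=S^{g-1}X$. Let $Z=Q_1\times_{\Pic}Q_2$. Topologically, $Q$ is obtained by gluing a $\mathbb P^1$-bundle over $Z$ to $Q_1\sqcup Q_2$ along two sections. In degree $i=a-1\leq1$, the cohomology of $Q_1$ and $Q_2$ comes from $\Pic$. The Mayer--Vietoris sequence thus embeds
$$\mathrm{Coker}\big(H^i(\Pic^{-a})\to H^i(Z)\big)$$
in $H^{i+1}(Q)$. This cokernel has weights $\leq i$, so it suffices to make it nonzero.

Put $M=K_X\xi^{-1}$, of degree $g-1+a$. By Riemann--Roch, the image $Z_0$ of $Z$ in $S^aX$ consists of the divisors contained in a member of $|M|$. The fibres of $Z\to Z_0$ are projective spaces, so $H^i(Z)=H^i(Z_0)$.

If $a=1$, take $M=\cO(x_1+\cdots+x_g)$ with general $x_j$. Then $Z_0$ consists of $g\geq2$ points.

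If $a=2$, take $M=K_X(x-D)$, with $x$ a general point and $D$ a general effective divisor of degree $g-2$. Then $|M|=x+|K_X-D|$ is a pencil. So $Z_0$ is a curve containing $x+X$ and at least one other one-dimensional component. If $X$ is not hyperelliptic, $S^2X$ contains no rational curve. If $X$ is hyperelliptic, $|K_X-D|$ has a base point $y\ne x$, and $y+X\subset Z_0$. In both cases $\dim H^1(Z_0)>2g$.
\end{proof}

\pp{6.2.} The stack of rank two bundles with a line subsheaf is smooth, and proper over $\Bun_{GL_2}$. The direct image of $\qlb$ has class $\sum_n[H^*(S^nX)]e_{\lambda+n\alpha}$. By Lemmas \ref{L:member} and \ref{L:impure}, some $R_\lambda$ for $GL_2$ has an impure stalk at $V$. This stalk is the cohomology of a stack of stable maps to $\mathbb P(V)$.

Let $P\subset G$ have a Levi $L$ of semisimple rank one. As $\deg V$ is even, $\mathbb P(V)$ comes from an $SL_2$-bundle, and hence from an $L$-bundle $F_L$. So some $R^L_\lambda$ is impure at $F_L$.

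Twist $F_L$ and $\lambda$ by a central cocharacter of $L$ which is very positive on the unipotent radical of $P$, and let $F$ be the induced $G$-bundle. In a Pl\"ucker embedding of $F/P$, the given section corresponds to a line subbundle whose degree exceeds all slopes of the quotient. So it is the only section of at least that degree. Hence the fibre of $\mathcal K^\lambda$ over $F$ has the same cohomology as the fibre for $L$ over $F_L$. Thus $R_\lambda$, and therefore one of its summands, is impure at $F$. \qed

\end{document}
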